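\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\armh}{L_{\mathrm{horiz}}}
\newcommand{\armv}{L_{\mathrm{vert}}}
\newcommand{\muG}{\mu_{\mathrm{G}}}
\newcommand{\muR}{\mu_{\mathrm{R}}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ph}{\varphi}
\newcommand{\bph}{\bar\varphi}
\newcommand{\bth}{\bar\theta}
\newcommand{\ytop}{y_{\mathrm{top}}}
\newcommand{\ybot}{y_{\mathrm{bot}}}
\DeclareMathOperator{\dist}{dist}

\title{Sharp upper bounds in the moving sofa problem\\ and its ambidextrous variant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

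\begin{abstract}
Moser's moving sofa problem asks how large a planar shape can be if it is to pass a right-angled corner in a hallway of unit width. Kallus and Romik bounded the area by $2.37$, and Baek showed that the maximum is $2.2195\ldots$, the area of Gerver's sofa. We prove a stronger bound: the area of any moving sofa, connected or not, falls short of this value by at least a constant times the square of its distance from Gerver's sofa. The exponent is optimal. In particular the maximizer is unique, as Gerver conjectured. We also solve the ambidextrous moving sofa problem, by showing that Romik's shape, of area $1.6449\ldots$, is the unique largest connected shape that can turn both left and right. The proofs are based on counting how often the inner walls of the hallway pass over each point of the plane.
\end{abstract}

\section{Introduction}

The \textbf{moving sofa problem} goes back to a 1966 question of Leo Moser \cite{moser}:

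\begin{quote}
\textit{How large can a planar shape be, if it has to be carried around a right-angled corner in a hallway of width one?}
\end{quote}

To make this precise, put
\[
H=\R\times[0,1],\quad \armh=(-\infty,1]\times[0,1],\quad \armv=[0,1]\times(-\infty,1],\quad L_0=\armh\cup\armv .
\]
We call a nonempty compact set $S\subset H$ a \textbf{moving sofa} if some horizontal translate of $S$ lies in $\armh$ and can be brought into $\armv$ by a continuous rigid motion inside $L_0$. Unlike earlier authors, we do not require $S$ to be connected. The net clockwise angle of the motion is its \textbf{rotation angle}. Area is denoted by $\lambda$.

In 1992 Gerver \cite{gerver} constructed a moving sofa $G$, now called \textbf{Gerver's sofa}, of area
\[
\muG=2.21953166\ldots,
\]
and conjectured that it is the unique shape of largest area. For connected sofas, Hammersley \cite{hammersley} had proved the upper bound $2\sqrt2$, which Kallus and Romik \cite{kr} lowered to $2.37$ by a computer-assisted argument. Baek then proved the bound $1+\pi^2/8$ under an injectivity hypothesis \cite{baek1}, and finally the exact bound $\muG$ \cite{baek2}. His proof selects one maximizer, a limit of optimal polygons, and shows that its area is at most $\muG$. His theorem does not describe the other maximizers, if there are any, or the sofas whose area is close to the maximum.

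Our first result is an upper bound that settles both matters. Let
\[
\dist(S,G)=\inf_{w\in\R^2}\lambda\big(S\,\triangle\,(G+w)\big).
\]

\begin{thm}[Sharp area upper bound in the moving sofa problem]\label{thm:main}
There is an absolute constant $c>0$ such that every moving sofa $S$, connected or not, satisfies
\begin{equation}\label{eq:main}
\lambda(S)\le \muG-c\,\dist(S,G)^2 .
\end{equation}
If $\lambda(S)=\muG$, then $S$ is a translate of $G$. The exponent $2$ cannot be replaced by a smaller one, even for connected sofas.
\end{thm}

Kallus and Romik also proved that a largest sofa has to rotate by at least $81.2^\circ$, and conjectured that every largest sofa needs a full right angle. Baek showed that the maximizer he selects can be moved with rotation angle $\pi/2$. We confirm the conjecture and find the order of the area that is lost by rotating less. Let $\mu_*(\beta)$ be the supremum of the areas of the moving sofas that have a motion with rotation angle $\beta$.

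\begin{thm}[Sharp rotation bound in the moving sofa problem]\label{thm:angle}
There are absolute constants $c,C>0$ such that
\[
\muG-C(\pi/2-\beta)\le\mu_*(\beta)\le\muG-c(\pi/2-\beta)\qquad(0\le\beta\le\pi/2).
\]
\end{thm}

Our last result concerns shapes that can turn both ways. An \textbf{ambidextrous moving sofa} is a connected moving sofa whose reflection in the line $y=1/2$ is also a moving sofa. The problem of finding the largest one goes back to Conway and others. After numerical work of Gibbs \cite{gibbs}, Romik \cite{romik} constructed an ambidextrous moving sofa $\Sigma$ of area
\[
\muR=\sqrt[3]{3+2\sqrt2}+\sqrt[3]{3-2\sqrt2}-1+\arctan\frac{\sqrt[3]{\sqrt2+1}-\sqrt[3]{\sqrt2-1}}{2}=1.64495521\ldots
\]
and proposed it as the solution. Kallus and Romik pointed out that their bound $2.37$ applies to this problem too, and asked for better ones. The best bound we know of in the literature is $\muG$, from Baek's theorem. We close the gap.

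\begin{thm}[Solution of the ambidextrous moving sofa problem]\label{thm:ambi}
Every ambidextrous moving sofa $S$ satisfies $\lambda(S)\le\muR$, with equality only if $S$ is a translate of $\Sigma$.
\end{thm}

Our approach owes much to earlier work. The description of a sofa by rotating hallways, and the differential equations behind $G$ and $\Sigma$, come from Gerver \cite{gerver} and Romik \cite{romik}. From Baek \cite{baek1,baek2} we take the decomposition of a sofa into a cap and a niche, the division of the niche into a core and two tails, and the idea of bounding the area by a concave quadratic functional. Baek's bound requires an injectivity condition on the path of the inner corner, which he derives from maximality. The new point behind Theorems~\ref{thm:main} and~\ref{thm:angle} is that this condition can be dropped. The error caused by its failure is at most the number of times that a wall passes over a point in the wrong direction, integrated over the plane. This integral is explicit, and the concavity absorbs it. We do not use Baek's theorem, so we obtain a short proof of it along the way. For Theorem~\ref{thm:ambi} we cut the sofa into four pieces of equal length, which separates the two turns and leads to a rotation-invariant variational problem that can be solved exactly.

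Section~\ref{sec:paths} sets up the counting. Section~\ref{sec:caps} proves an area bound for caps, from which Theorems~\ref{thm:main} and~\ref{thm:angle} are deduced in Section~\ref{sec:stability}. Section~\ref{sec:variational} solves the variational problem, and Section~\ref{sec:ambi} proves Theorem~\ref{thm:ambi}. These last two sections are independent of Sections~\ref{sec:caps} and~\ref{sec:stability}.

\section{Rotation paths and crossing numbers}\label{sec:paths}

We begin with notation. Points are written $z=(x,y)$, and
\[
u_t=(\cos t,\sin t),\quad v_t=(-\sin t,\cos t),\quad (x_1,y_1)\times(x_2,y_2)=x_1y_2-y_1x_2,\quad r_\pm=\max(\pm r,0).
\]
Integrals without limits are over $0\le t\le\pi/2$. The letters $c,C$ stand for positive absolute constants. A compact set $S$ has support function $h(\alpha)=\max_{z\in S}z\cdot u_\alpha$, and we call $d_\alpha(z)=h(\alpha)-z\cdot u_\alpha$ the \textbf{depth} of $z$ in direction $\alpha$. Recall that $h$ is Lipschitz, that the maximum is attained at $hu_\alpha+h'v_\alpha$ whenever $h'(\alpha)$ exists, and that the convex hull of $S$ has area $\frac12\int_0^{2\pi}(h^2-h'^2)$.

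The first lemma is essentially Gerver's \cite{gerver}. We include the proof to show that it does not need connectedness.

\begin{lem}\label{lem:motion}
Let $S$ be a moving sofa with $\lambda(S)>\sqrt2$ and rotation angle $\beta$, and put $\gamma=(\pi/2-\beta)_+$. Then $\gamma<\pi/4$ and $\sin\gamma\le1/\lambda(S)$, the width of $S$ in direction $u_{\pi/2-\gamma}$ is at most $1$, and
\begin{equation}\label{eq:depth}
\min\big(d_t(z),d_{t+\pi/2}(z)\big)\le1\qquad\text{for all }z\in S
\end{equation}
whenever $0\le t\le\pi/2-\gamma$.
\end{lem}

\begin{proof}
Seen from the sofa, the hallway turns counterclockwise from angle $0$ to angle $\beta$. At angle $-\pi/4$ it would meet every horizontal line in a segment of length $\sqrt2$, so this angle never occurs and $\beta>-\pi/4$. If $\beta<\pi/2$, then $S$ lies in the intersection of $H$ with a unit strip with normal $u_\beta$. This is a rhombus of area $\sec\beta$, which gives the bounds on $\gamma$. Every angle $t\in[0,\beta]$ occurs, and at that moment each point of $S$ lies in one of the two arms. This gives \eqref{eq:depth}.
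\end{proof}

To deal with the missing angles we will use the set
\[
\Delta_\gamma=\big\{z:\ z\cdot u_{\pi/2-\gamma}\le1,\ \ z\cdot u_{\pi/2}\le1,\ \ z\cdot u_t>1\text{ for some }t\in[\pi/2-\gamma,\pi/2]\big\}.
\]
It is the region between an arc of the unit circle and the tangents at the ends of the arc. Its area is $\tan(\gamma/2)-\gamma/2$, and its points have $y\ge\cos\gamma$.

Let $p,q$ be Lipschitz functions on $[0,\pi/2]$, and put $P=p-1$, $Q=q-1$. The hallway at angle $t$ with outer walls on the lines $z\cdot u_t=p(t)$ and $z\cdot v_t=q(t)$ has its inner corner at
\[
\bx(t)=(X(t),Y(t))=P(t)u_t+Q(t)v_t .
\]
Following \cite{romik}, we call $\bx$ the \textbf{rotation path} of $(p,q)$. We write its velocity as
\[
\bx'=-a\,u_t+b\,v_t,\qquad a=Q-P',\quad b=P+Q'.
\]
Direct computation gives
\begin{gather}
pu_t+p'v_t=\bx+u_t-av_t,\qquad qv_t-q'u_t=\bx+v_t-bu_t,\label{eq:contact}\\
\frac12\int(p^2-p'^2+q^2-q'^2)=\frac\pi2+\int\Big(P+Q+\bx\times\bx'-\frac12|\bx'|^2\Big).\label{eq:outer}
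\end{gather}
For a point $z$, let $P_z(t)=P(t)-z\cdot u_t$ and $Q_z(t)=Q(t)-z\cdot v_t$. Then
\begin{equation}\label{eq:PQ}
P_z'=Q_z-a,\qquad Q_z'=b-P_z .
\end{equation}
The quadrant behind the inner walls at time $t$, and the union of these quadrants, are
\[
U_t=\{z:P_z(t)>0,\ Q_z(t)>0\},\qquad U=U(p,q)=\bigcup_{0\le t\le\pi/2}U_t .
\]
Together with any point, $U_t$ contains all points vertically below it.

Thus $z\in U$ exactly when the curve $t\mapsto(P_z(t),Q_z(t))$ visits the open first quadrant. For $j=0,1,2,3$ and an interval $I$, let $n_j(z,I)$ be the number of times in $I$ at which this curve crosses the half-axis of argument $j\pi/2$ counterclockwise.

\begin{lem}\label{lem:cross}
For almost every $z$, the curve $(P_z,Q_z)$ avoids the origin and meets the axes only in finitely many transversal crossings. For $j=0,1,2,3$, the integral of $n_j(\cdot,I)$ over the plane equals, respectively,
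\[
\frac12\int_I b_+^2,\qquad \frac12\int_I a_+^2,\qquad \frac12\int_I b_-^2,\qquad \frac12\int_I a_-^2 .
\]
\end{lem}

\begin{proof}
We have $(P_z(t),Q_z(t))=(0,r)$ exactly when $z=\bx(t)-rv_t$. The map $(t,r)\mapsto\bx(t)-rv_t$ is locally Lipschitz with Jacobian $|r-a(t)|$, and $P_z'(t)=r-a(t)$ by \eqref{eq:PQ}. By the area formula \cite[Sec.~3.3]{eg}, almost every $z$ has finitely many preimages, and at each of them $r\ne0$ and the Jacobian exists and is nonzero. The crossing counts towards $n_1$ if $0<r<a(t)$, and towards $n_3$ if $a(t)<r<0$. Integrating the Jacobian over these ranges of $r$ gives $a_+^2/2$ and $a_-^2/2$. The other axis is handled in the same way by the map $\bx(t)-ru_t$.
\end{proof}

Next, fix $0\le t_1<t_2\le\pi/2$ and a horizontal line. Form a closed curve as follows. Start on the horizontal line, go along the line $z\cdot u_{t_1}=P(t_1)$ to $\bx(t_1)$, follow $\bx$ to $\bx(t_2)$, return to the horizontal line along $z\cdot v_{t_2}=Q(t_2)$, and close up horizontally. Let $k(z)$ be the winding number of this curve around $z$. By Green's formula, the integral of $k$ over the plane is $-\oint y\,dx$.

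\begin{lem}\label{lem:wind}
For almost every $z$, the curve $(P_z,Q_z)$ has a continuous argument $\omega$ such that
\begin{align*}
\omega(t_1)&\in(-3\pi/2,\pi/2), & \omega(t_2)-2\pi k(z)&\in(-2\pi,0) &&\text{if $z$ is above the horizontal line,}\\
\omega(t_1)&\in(-\pi/2,3\pi/2), & \omega(t_2)-2\pi k(z)&\in(-\pi,\pi) &&\text{if $z$ is below it.}
\end{align*}
\end{lem}

\begin{proof}
We have $\omega(t)=\arg(\bx(t)-z)-t$. Suppose $z$ is above the line, and follow $\arg(w-z)$ as $w$ runs along the closed curve. It starts in $(-\pi,0)$, and it lies in $2\pi k+(-\pi,0)$ when $w$ returns to the horizontal line. On the first segment $(w-z)\cdot u_{t_1}$ is a nonzero constant, so $\arg(w-z)-t_1$ does not meet $\pi/2+\pi\mathbb Z$. Likewise $\arg(w-z)-t_2$ does not meet $\pi\mathbb Z$ on the second segment. This gives the first line. For the second, replace $(-\pi,0)$ by $(0,\pi)$.
\end{proof}

\section{An area bound for caps}\label{sec:caps}

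A \textbf{cap} is a compact convex set $K\subset H$ that touches the line $y=1$ and contains its own projection onto the $x$-axis. That projection is its base. If $h$ is the support function of $K$, we take $p(t)=h(t)$ and $q(t)=h(t+\pi/2)$, and we call $N=U\cap\{y\ge0\}$ the \textbf{niche} of $K$. The set $K\setminus N$ is a moving sofa with rotation angle $\pi/2$.

For a cap, $Y(0)=Y(\pi/2)=0$. By \eqref{eq:contact}, $1+b(t)$ is the depth $d_t$ of the support point in direction $v_t$, and $1+a(t)$ is the depth $d_{t+\pi/2}$ of the support point in direction $u_t$. In particular $a,b\ge-1$ almost everywhere. The directions in $[\pi,2\pi]$ contribute nothing to the area integral, so \eqref{eq:outer} gives
\begin{equation}\label{eq:caparea}
\lambda(K)=\frac\pi2+\int\Big(P+Q-2YX'-\frac12|\bx'|^2\Big).
\end{equation}

\paragraph{Gerver's sofa.} We need the following description of $G$. The construction is due to Gerver \cite{gerver} and, in this parametrization, to Romik \cite{romik}. A rigorous verification of its geometry is given by Trela \cite[Secs.~3--6]{trela}. There are four constants
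\[
\ph=0.03917\ldots,\quad\theta=0.68130\ldots,\quad A=0.09442\ldots,\quad B=1.39920\ldots,
\]
and we write $\bph=\pi/2-\ph$, $\bth=\pi/2-\theta$.

\begin{itemize}
\item[(G1)] $G=K_G\setminus N_G$, where $K_G$ is a cap symmetric about the $y$-axis that contains its niche $N_G$. The set $G$ is the closure of its interior. The top edge of $K_G$ and the niche lie in $|x|\le0.81$, and the base of $K_G$ contains $[-1.6,1.6]$.

\item[(G2)] The rotation path $\bx_G$ is $C^1$, and $b_G(t)=a_G(\pi/2-t)$. Both $a_G$ and $Y_G$ are positive on $(0,\pi/2)$, and $a_G(0)=0$, $a_G(\ph)=A$, $b_G(\ph)=B$. The function $\rho=p_G+p_G''$ equals $0$, $b_G$, $(1+b_G)/2$, $1/2$ on the intervals $(0,\ph)$, $(\ph,\bth)$, $(\bth,\bph)$, $(\bph,\pi/2)$, respectively. Equivalently,
\begin{equation}\label{eq:balance}
\rho=b_G\one_{(\ph,\bph)}+(1-\rho)\one_{(\bth,\pi/2)} .
\end{equation}

\item[(G3)] $N_G$ is the region between the $x$-axis and a graph made of three arcs. The middle arc is $\bx_G([\ph,\bph])$. The right arc is $\bB(t)=\bx_G(t)-a_G(t)v_t$, $\bth\le t\le\pi/2$, which descends from $\bx_G(\ph)$ to the $x$-axis with velocity $-(1-\rho)v_t$. The left arc is its mirror image.

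\item[(G4)] $\bx_G(t)\cdot u_\alpha\le h_G(\alpha)-0.17$ for $0\le t\le\pi/2$ and $0\le\alpha\le\pi$.
\end{itemize}

Since $a_G'=1+b_G-\rho$, the function $a_G$ is increasing, and $a_G'\ge1$ on $(0,\bth)$. On $[\bth,\bph]$ it equals $B-\frac12(1+A)(\bph-t)-\frac14(\bph-t)^2$, which is concave and has the value $1.03\ldots$ at $t=1$. Hence
\begin{equation}\label{eq:aG}
a_G(t)\ge\min(t,1)\ge\sin t,\qquad b_G(t)\ge\min(\pi/2-t,1)\ge\cos t .
\end{equation}

For an arbitrary cap, put $\tilde a=a-a_G$ and $\tilde b=b-b_G$, and define the \textbf{deficit density}
\[
D=\big(\tilde a^2-a_-^2\one_{[\ph,\pi/2]}\big)+\big(\tilde b^2-b_-^2\one_{[0,\bph]}\big).
\]
If $-1\le a<0$, then $a_-/|\tilde a|=a_-/(a_G+a_-)\le1/(1+\sin t)$, and similarly for $b$. Therefore
\begin{equation}\label{eq:Dweights}
D\ge m(\sin t)\,\tilde a^2+m(\cos t)\,\tilde b^2,\qquad m(r)=1-(1+r)^{-2},
\end{equation}
where the first weight can be replaced by $1$ on $[0,\ph]$ and the second by $1$ on $[\bph,\pi/2]$. As $m(\sin\ph)>0.07$, and $\tilde b^2-b_-^2\ge b_G^2$ when $b\le 0$, we get
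\begin{equation}\label{eq:Dlower}
D\ge0.07\,|\bx'-\bx_G'|^2,\qquad\text{and}\qquad D\ge b_G^2\ \text{ wherever } b\le0 .
\end{equation}
The main result of this section is the following.

\begin{prop}\label{prop:cap}
Every cap whose base has length at least $2.1$ satisfies
\[
\lambda(K)-\lambda(N)\le\muG-\frac19\int D .
\]
\end{prop}

We first bound the niche from below. Apply the construction of Lemma~\ref{lem:wind} with $t_1=\ph$, $t_2=\bph$ and the $x$-axis. The integral of $k$ is
\[
M_0(\bx)=-\int_\ph^{\bph}YX'+\frac{\tan\ph}2\big(Y(\ph)^2+Y(\bph)^2\big).
\]
This accounts for the core of the niche. For the right tail, let
\[
M_R(\bx)=\int_{\bth}^{\pi/2}\Big(P_{\bB(t)}(t)-\frac{\cos t}{\cos\ph}\,P_{\bB(t)}(\ph)\Big)(1-\rho(t))\,dt .
\]
Here $\bB$ and $\rho$ belong to Gerver's sofa, so $M_R$ is an affine function of $\bx$. Geometrically, at the height $y$ of $\bB(t)$ we take the signed horizontal distance from the line $z\cdot u_\ph=P(\ph)$ to the line $z\cdot u_t=P(t)$, and we integrate it against $|dy|=(1-\rho)\cos t\,dt$. Define $M_L$ by reflection in the $y$-axis, and put $M=M_0+M_R+M_L$. By (G3), $M(\bx_G)=\lambda(N_G)$.

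\begin{lem}\label{lem:niche}
Every cap whose base has length at least $2.1$ satisfies
\[
M(\bx)\le\lambda(N)+\frac12\int_\ph^{\pi/2}a_-^2+\frac12\int_0^{\bph}b_-^2 .
\]
\end{lem}

\begin{proof}
By the geometric description, $M_R\le\lambda(T_R)$ and $M_L\le\lambda(T_L)$, where
\begin{align*}
T_R&=\{z\in H:\ P_z(\ph)<0<P_z(t)\text{ for some }t>\ph\},\\
T_L&=\{z\in H:\ Q_z(\bph)<0<Q_z(t)\text{ for some }t<\bph\}.
\end{align*}
Put $n(z)=n_3(z,[\ph,\pi/2])+n_2(z,[0,\bph])$. By Lemma~\ref{lem:cross} it suffices to show that, almost everywhere,
\begin{equation}\label{eq:pointwise}
k+\one_{T_R}+\one_{T_L}\le\one_N+n .
\end{equation}
The assumption on the base gives, for $y\le1$,
\begin{equation}\label{eq:wide}
P_z(\ph)+Q_z(\bph)\ge2.1\cos\ph-2-2y\sin\ph>0 .
\end{equation}
Let $\omega$ be as in Lemma~\ref{lem:wind}. Each time in $[\ph,\bph]$ at which $\omega$ rises through a value congruent to $\pi$ or $3\pi/2$ modulo $2\pi$ contributes $1$ to $n$. There are three cases.

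\emph{Case 1: $y<0$.} We must show that $k\le n$, so let $k\ge1$. If $P_z(\ph)>0$, then $\omega(\ph)<\pi/2$ and $\omega(\bph)>(2k-1)\pi$, so $\omega$ rises through $k$ odd multiples of $\pi$. Otherwise $Q_z(\bph)>0$ by \eqref{eq:wide}. Then $\omega(\ph)<3\pi/2$ and $\omega(\bph)>2\pi k$, so $\omega$ rises through $k$ values congruent to $3\pi/2$.

\emph{Case 2: $y>0$ and $k\ge1$.} Now $\omega(\ph)<\pi/2$ and $\omega(\bph)>2\pi(k-1)$. So $\omega$ takes a value in $(0,\pi/2)$, which means that $z\in N$. It also rises through $\pi+2\pi j$ for $0\le j\le k-2$. If $z\in T_R$, then $\omega(\ph)<-\pi/2$, and $\omega$ rises through $-\pi/2$ as well. If $z\in T_L$, then $\omega(\bph)>(2k-1)\pi$, and $\omega$ rises through $(2k-1)\pi$ as well. Thus $n\ge k-1+\one_{T_R}+\one_{T_L}$.

\emph{Case 3: $y>0$ and $k\le0$.} The sets $T_R$ and $T_L$ are disjoint by \eqref{eq:wide}, so the left side of \eqref{eq:pointwise} is at most $1$, and by symmetry we may assume that $z\in T_R$. Then $P_z$ changes from negative to positive at some time after $\ph$. If $Q_z>0$ at that time, then $z\in N$. If $Q_z<0$, then $n\ge1$.
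\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cap}]
By \eqref{eq:caparea}, $\lambda(K)-M(\bx)$ is a polynomial of degree two in $\bx$. Its value at $\bx_G$ is $\muG$. We expand it in
\[
\bx-\bx_G=(\xi,\eta)=\tilde Pu_t+\tilde Qv_t,\qquad \eta(0)=\eta(\pi/2)=0 .
\]
The symmetry of $G$ exchanges the roles of $\tilde P$ and $\tilde Q$, so for the linear term it is enough to follow $\tilde P$. Since $p_G'(0)=-a_G(0)=0$ and $\tilde P(\pi/2)=0$, the left side of \eqref{eq:outer} shows that $\lambda(K)$ contributes $\int\rho\tilde P$. After an integration by parts, the linear term of $M_0$ is
\[
\int_\ph^{\bph}(b_G\tilde P+a_G\tilde Q)+\frac{Y_G(\ph)}{\cos\ph}\big(\tilde P(\ph)+\tilde Q(\bph)\big).
\]
The linear term of $M_R$ is $\int_{\bth}^{\pi/2}(1-\rho)\tilde P-Y_G(\ph)\tilde P(\ph)/\cos\ph$, because $\bB$ descends by $Y_G(\ph)$. By \eqref{eq:balance}, the linear term of $\lambda(K)-M$ vanishes. Its quadratic term is
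\[
-\frac12\int(\tilde a^2+\tilde b^2)-2\int\eta\xi'+\int_\ph^{\bph}\eta\xi'-\frac{\tan\ph}2\big(\eta(\ph)^2+\eta(\bph)^2\big).
\]
With $J=[0,\ph]\cup[\bph,\pi/2]$, Lemma~\ref{lem:niche} now gives
\begin{equation}\label{eq:expansion}
\lambda(K)-\lambda(N)\le\muG-\frac12\int D-\int\eta\xi'-\int_J\eta\xi' .
\end{equation}

Put $\zeta=\tilde a\sin t+\tilde b\cos t=\eta'\cos2t-\xi'\sin2t$. Then
\[
-\eta\xi'+\Big(\frac12\eta^2\cot2t\Big)'=\frac{\zeta\eta}{\sin2t}-\frac{\eta^2}{\sin^22t}\le\frac{\zeta^2}4 .
\]
As $\eta$ is Lipschitz and vanishes at both ends, it follows that $-\int\eta\xi'\le\frac14\int\zeta^2$. Also $\int_J\eta^2\le\ph^2\int_J\eta'^2$, so $-\int_J\eta\xi'\le0.02\int_J(\tilde a^2+\tilde b^2)$.

By \eqref{eq:Dweights}, the Cauchy--Schwarz inequality and the concavity of $r/(2+r)$,
\[
\zeta^2\le\Big(1+\frac{\sin t}{2+\sin t}+\frac{\cos t}{2+\cos t}\Big)D\le\Big(1+\frac2{1+2\sqrt2}\Big)D\le1.53\,D .
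\]
We use this outside $J$. On $J$ we have $D\ge0.74(\tilde a^2+\tilde b^2)$, so there $\frac14\zeta^2+0.02(\tilde a^2+\tilde b^2)\le0.37D$. The last two terms of \eqref{eq:expansion} therefore add up to at most $0.3825\int D$, and $0.5-0.3825>1/9$.
\end{proof}

\section{Stability and the angle of rotation}\label{sec:stability}

To apply Proposition~\ref{prop:cap} we need the niche to lie inside the cap, and for a disconnected sofa this may fail. The remedy is to push the pieces together.

\begin{lem}\label{lem:gaps}
Let $S$ be a nonempty compact set. There are maps $T_\tau:S\to\R^2$, $0\le\tau\le1$, jointly continuous in $\tau$ and $z$, such that $T_0$ is the identity and the sets $S_\tau=T_\tau(S)$ have the following properties. They all have the same area. The projection of $S_1$ onto the $x$-axis is an interval. For $0\le\alpha\le\pi$, the depth $d_\alpha$ of $T_\tau z$ in $S_\tau$ is at most the depth $d_\alpha$ of $z$ in $S$.
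\end{lem}

\begin{proof}
Call a bounded complementary interval of the projection of $S$ a gap. Over each gap, the upper boundary of the convex hull of $S$ is a segment. Let $w_i$ be these segments, regarded as vectors pointing to the right, so that $\sum|w_i|<\infty$. Put
\[
T_\tau z=z-\tau\sum_{\text{gaps left of }z}w_i .
\]
This map is continuous and translates each vertical section. On abscissas it is a nondecreasing Lipschitz map with derivative $1$ almost everywhere on the projection of $S$, so it preserves area. For $\tau=1$ it closes all gaps.

Fix $\alpha\in[0,\pi]$ and a point $z_0\in S$ of depth $0$. Along the upper boundary of the hull, $z\cdot u_\alpha$ is nondecreasing to the left of $z_0$ and nonincreasing to the right. So $w_i\cdot u_\alpha\ge0$ for the gaps left of $z_0$, and $w_i\cdot u_\alpha\le0$ for the others. Moreover $d_\alpha(z)$ is at least the sum of $|w_i\cdot u_\alpha|$ over the gaps between $z$ and $z_0$. With $\nu=\sum_i(w_i\cdot u_\alpha)_+$, it follows that
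\[
z\cdot u_\alpha-\tau\nu\le T_\tau z\cdot u_\alpha\le h(\alpha)-\tau\nu\qquad(z\in S).
\]
This proves the claim about depths.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\epsilon=\muG-\lambda(S)$, which we do not yet know to be nonnegative. Let $\epsilon_0\le0.01$ be a small positive absolute constant. If $\epsilon\ge\epsilon_0$, then \eqref{eq:main} holds for small $c$, since $\dist(S,G)\le2\muG$. So assume that $\epsilon<\epsilon_0$. Lemma~\ref{lem:motion} gives $\gamma<0.472$.

\emph{Completing the rotation.} If $\gamma=0$, let $S'=S$. Otherwise $S$ lies in a rhombus formed by unit strips with normals $u_{\pi/2-\gamma}$ and $u_{\pi/2}$. Obtain $S'$ from $S$ by deleting the two regions between the inscribed circle and the obtuse vertices. Each is congruent to $\frac12\Delta_\gamma$, so
\[
\lambda(S\setminus S')\le\tfrac12\big(\tan(\gamma/2)-\gamma/2\big)\le\gamma^3/46 .
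\]
The depths in $S'$ satisfy $d_t\le1$ for $\pi/2-\gamma\le t\le\pi/2$, and so they satisfy \eqref{eq:depth} for all $t\in[0,\pi/2]$. The sets $S'_\tau$ of Lemma~\ref{lem:gaps} inherit both properties.

Translate $S'_\tau$ so that its top is at height $1$ and its horizontal extent is centered at $0$. Let $K_\tau$ be the smallest cap containing it. The two sets have the same support function $h_\tau$ on $[0,\pi]$, so $S'_\tau\subset K_\tau\setminus N_\tau$, where $N_\tau$ is the niche. The base of $K_\tau$ has length at least $\lambda(S')>2.1$. Since $1+b(t)$ is the depth $d_t$ of a point of $S'_\tau$, we have $b\le0$ on $[\pi/2-\gamma,\pi/2]$. By \eqref{eq:aG} and \eqref{eq:Dlower}, the deficit density of $K_\tau$ satisfies $\int D\ge\gamma^3/3$.

Suppose that $N_\tau\subset K_\tau$. Then Proposition~\ref{prop:cap} gives
\[
\epsilon\ge\frac19\int D-\frac{\gamma^3}{46}\ge\Big(\frac19-\frac3{46}\Big)\int D\ge\frac1{22}\int D .
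\]
Our normalization means that $\eta(0)=0$ and $\xi(0)+\xi(\pi/2)=0$. So \eqref{eq:Dlower} yields
\begin{equation}\label{eq:close}
0\le\gamma^3\le66\,\epsilon,\qquad \delta_\tau:=\max_{[0,\pi]}|h_\tau-h_G|\le C\sqrt\epsilon .
\end{equation}

\emph{The niche lies in the cap.} Consider a cap with base $[x_1,x_2]$. Its niche is the union of the triangles $U_t\cap\{y\ge0\}$, $0<t<\pi/2$. These lie over the base, because $P(t)\le x_2\cos t$ and $Q(t)\le-x_1\sin t$. For $\tau=1$, the vertical line through a point $z$ of the niche therefore contains a point of $S'_1$. That point is not in $U$, so it is above $z$. Hence $N_1\subset K_1$, and \eqref{eq:close} holds for $\tau=1$.

For any $\tau$ with $\delta_\tau\le0.07$, property (G4) and the inequality $(1+\sqrt2)\delta_\tau<0.17$ show that the apex of each nonempty triangle lies in $K_\tau$. So again $N_\tau\subset K_\tau$, and \eqref{eq:close} holds. Choose $\epsilon_0$ with $C\sqrt{\epsilon_0}<0.07$. As $\delta_\tau$ is continuous in $\tau$, we conclude that $N_\tau\subset K_\tau$ and \eqref{eq:close} hold for all $\tau$. From now on we take $\tau=0$, drop the subscript, and translate $S$ together with $S'$.

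\emph{Stability and uniqueness.} Clearly $\lambda(K\setminus K_G)\le C\delta$. For Gerver's path, a point $z$ at distance $r$ below $\bx_G(t)$, $\ph\le t\le\bph$, has $P_z(t),Q_z(t)\ge r\sin\ph$. A point at distance $r$ below $\bB(t)$ has $P_z(t)\ge r\sin\bth$ and $Q_z(t)\ge a_G(t)>0.8$. So by (G3), $N$ contains every point of $N_G$ that is more than $\delta/\sin\ph$ below the upper boundary of $N_G$, and $\lambda(N_G\setminus N)\le C\delta$. Therefore
\[
\lambda(S\,\triangle\,G)=2\lambda(S\setminus G)+\epsilon\le C(\gamma^3+\delta)+\epsilon\le C\sqrt\epsilon,
\]
which is \eqref{eq:main}. If $\epsilon=0$, then $\gamma=\delta=0$, so $S$ is a closed subset of $G$ of full measure. By (G1), $S=G$.

\emph{Sharpness.} Since $b_G(\ph)=B>1$, there is an open interval in $(\ph,\theta)$ on which $\rho=b_G>1.1$. Let $\chi\ge0$ be a nonzero smooth function supported in a compact subinterval $I$. For small $\delta>0$, replacing $p_G$ by $p_G+\delta\chi$ gives a cap $K^\delta$, with niche $N^\delta$, and
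\[
\lambda(K^\delta)=\lambda(K_G)+\delta\int\rho\chi+O(\delta^2).
\]
Let $z\in N^\delta\setminus N_G$, and let $P_z,Q_z$ refer to Gerver's path. There is a largest $r\in[0,\delta)$ such that $P_z+r\chi\le0$ on the closure of $\{Q_z>0\}$, and equality holds at some $t\in I$ in that closure. At this $t$ we have $(P_z+r\chi)''=\rho-1+O(\delta)>0$, so $t$ is not a local maximum. Hence $Q_z(t)=0$, that is, $z=\bx_G(t)+r\chi(t)u_t$. Such points cover an area of at most $\delta\int b_G\chi+O(\delta^2)$.

The moving sofa $S^\delta=K^\delta\setminus N^\delta$ thus has area at least $\muG-C\delta^2$. It is connected, since its niche stays away from the upper boundary of its cap. Finally, $\lambda(S^\delta\triangle(G+w))$ is at least $c\delta-C|w|$ because of the bulge $K^\delta\setminus K_G$. It is also at least $c\min(|w|,1)$, because $S^\delta$ and $G$ coincide in $x\le-0.81$. So $\dist(S^\delta,G)\ge c\delta$.
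\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:angle}]
Put $\gamma=\pi/2-\beta$. If we stop Gerver's motion at angle $\beta$, the set $G\cap\{z\cdot u_\beta\ge P_G(\beta)\}$ is in the vertical arm. It contains all points of $G$ with $y\ge C\gamma$. This proves the lower bound.

For the upper bound we keep the notation of the previous proof. We may assume that $\epsilon$ is less than a small absolute constant, so that $\gamma$ and $\delta$ are small by \eqref{eq:close}. By (G1) and compactness there is an absolute $t_0>0$ such that, for small $\delta$, the support points of $K$ in the directions $v_t$, $0\le t\le t_0$, have $x\ge-0.9$. For these $t$ we get $Q(t)\le0.9\sin t$. The same holds for $t\ge t_0$, since (G1) implies $Q_G(t)\le0.81\sin t$. Hence $N$ lies in $x\ge-0.9$, and $K\setminus N$ contains the rectangle $[-1.2,-1]\times[0,0.1]$.

The top of $K$ also lies in $x\ge-0.9$. So the condition $d_\beta\le1$ shows that the points of $S'$ satisfy
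\[
x\sin\gamma+y\cos\gamma\ge\cos\gamma-0.9\sin\gamma-1 .
\]
For $x\le-1$ and small $\gamma$ this forces $y\ge\gamma/20$. Thus $S'$ misses a part of the rectangle of area $\gamma/100$. As $\lambda(K\setminus N)\le\muG$, we obtain $\epsilon\ge\gamma/100-\gamma^3/46\ge\gamma/200$.
\end{proof}

\section{A variational problem for Romik's constant}\label{sec:variational}

In this section we solve the optimization problem to which Theorem~\ref{thm:ambi} will be reduced. Let
\[
\Phi(f)=\frac{f^2}2+\frac{(|f|-1/2)_+^2}2-\frac{(|f|-1.26)_+^2}{5.04}.
\]
This is an even, strictly convex function. Its derivative is $f$ on $[0,\frac12]$, is $2f-\frac12$ on $[\frac12,1.26]$, and is $(2-\frac1{2.52})f$ for $f\ge1.26$. The last term of $\Phi$ vanishes at the optimum, and is included to absorb an error term later on.

Consider paths $\bc\in H^1([0,\pi/2];\R^2)$ with $\bc(\pi/2)=-\bc(0)$. Write $\bc'=-f_1u_t+f_2v_t$, and define
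\[
F(\bc)=\frac{\pi-1}4+\int\Big(\frac32\,\bc\times\bc'-\Phi(f_1)-\Phi(f_2)\Big).
\]

\begin{prop}\label{prop:F}
The maximum of $F$ is $\muR/2$. Exactly one maximizer has $\bc(0)$ on the positive $x$-axis.
\end{prop}

\begin{proof}
The boundary condition gives $\|\bc\|_2\le\frac12\|\bc'\|_2$, so $\frac32\int\bc\times\bc'\le\frac34\|\bc'\|_2^2$. On the other hand $\Phi(f)\ge0.8f^2-C$. So maximizing sequences are bounded in $H^1$. Since $\Phi$ is convex and $\int\bc\times\bc'$ is continuous along weakly convergent sequences, a maximizer exists.

Put $g_i=\Phi'(f_i)$. The first variation in the direction of a path $\mathbf e$ is
\[
\int\big(3\,\bc\times\mathbf e'-(-g_1u_t+g_2v_t)\cdot\mathbf e'\big),
\]
and $\mathbf e'$ can be any square-integrable function. So at a maximizer $g_1=3\,\bc\cdot v_t$ and $g_2=3\,\bc\cdot u_t$. With $\Gamma(g)=3(\Phi')^{-1}(g)-g$, this implies
\begin{equation}\label{eq:ode}
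g_1'=\Gamma(g_2),\quad g_2'=-\Gamma(g_1),\qquad \big(g_1(\pi/2),g_2(\pi/2)\big)=\big(g_2(0),-g_1(0)\big).
\end{equation}

The ratio $\Gamma(g)/g$ is even and takes values in $(0,2]$. It is nonincreasing in $|g|$, and strictly decreasing for $\frac12\le|g|\le2.02$. The nonzero orbits of the differential equation are the level curves of $\int_0^{g_1}\Gamma+\int_0^{g_2}\Gamma$. They are nested, star-shaped, and invariant under a quarter turn. They are traversed clockwise with angular speed
\[
\frac{g_1\Gamma(g_1)+g_2\Gamma(g_2)}{g_1^2+g_2^2}\in(0,2].
\]
So a nonzero solution of \eqref{eq:ode} makes exactly one quarter turn in time $\pi/2$. The angular speed is nonincreasing along each ray from the origin, and strictly decreasing where $\frac12<g_1<2.02$. Therefore, once we have a solution of \eqref{eq:ode} that enters this range, no other orbit has the same period, and every nonzero solution is a time shift of ours.

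Such a solution is provided by Romik's path \cite{romik}. Let $w=\sqrt[3]{\sqrt2+1}-\sqrt[3]{\sqrt2-1}$ and $\kappa=\arctan(w/2)=0.2896\ldots$. Then $w^3+3w=2$, which gives $\tan(\pi/8+\kappa/2)=w$. Put
\[
(f_1,f_2)=\begin{cases}
\Big(\dfrac{\sin t}{2\sin\kappa},\ \dfrac{\cos t}{2\sin\kappa}-\dfrac12\Big), & 0\le t\le\kappa,\\[10pt]
\Big(\dfrac{\sin(\pi/8+t/2)}{\sin(\pi/8+\kappa/2)}-\dfrac12,\ \dfrac{\cos(\pi/8+t/2)}{\sin(\pi/8+\kappa/2)}-\dfrac12\Big), & \kappa\le t\le\pi/4,
\end{cases}
\]
and extend to $[0,\pi/2]$ by $f_1(\pi/2-t)=f_2(t)$. These functions are continuous and lie in $[0,1.251]$, and $f_1\le\frac12$ exactly on $[0,\kappa]$. Substitution shows that \eqref{eq:ode} holds.

It remains to evaluate $F$. The relations $g_1=3\,\bc\cdot v_t$ and $g_2=3\,\bc\cdot u_t$ give $3\,\bc\times\bc'=f_1g_1+f_2g_2$, and $\frac12f\Phi'(f)-\Phi(f)=\frac14(|f|-\frac12)_+$ for $|f|\le1.26$. So for our solution and its time shifts,
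\[
2F=\frac{\pi-1}2+\int\Big(f_1-\frac12\Big)_+=\frac{\pi-1}2+\Big(\cot\kappa-2-\frac\pi2+2\kappa\Big)+\Big(\frac12-\kappa\Big)=\cot\kappa-2+\kappa .
\]
Since $\cot\kappa=2/w=w^2+3$, this is $w^2+1+\kappa=\muR$. The zero solution has the smaller value $F=(\pi-1)/4$. Finally, $\bc(0)$ is on the positive $x$-axis exactly when $g_1(0)=0<g_2(0)$, which singles out one point of the orbit.
\end{proof}

\section{The ambidextrous moving sofa problem}\label{sec:ambi}

Throughout this section, $S$ is an ambidextrous moving sofa with $\lambda(S)\ge1.644$, translated so that its projection onto the $x$-axis is $[-2\ell,2\ell]$. We start with some rough bounds.

\begin{lem}\label{lem:apriori}
We have $0.41\le\ell\le1/\sqrt2$. For each of the two motions, the angle $\gamma$ of Lemma~\ref{lem:motion} satisfies $\tan\gamma\le0.77$ and $2\ell-\sin\gamma\ge0.55$.
\end{lem}

\begin{proof}
The inequalities $4\ell\ge\lambda(S)$ and $\sin\gamma\le1/\lambda(S)$ give two of the bounds.

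We claim that for each $t\in[0,\pi/2]$ the width of $S$ is at most $2$ in direction $u_t$ or in direction $v_t$. Let $\gamma_1,\gamma_2$ belong to the two motions. If $t>\pi/2-\gamma_1$ or $t<\gamma_2$, then $u_t$ or $v_t$ lies between two directions, $\gamma_i$ apart, in which the width is at most $1$. Its width is then at most $\sec(\gamma_i/2)<2$. For the remaining $t$, \eqref{eq:depth} holds both for the pair of directions $u_t,v_t$ and for the pair $-u_t,-v_t$. Use coordinates along $u_t,v_t$ with origin at the center of the bounding rectangle of $S$. If both widths exceeded $2$, then $S$ would miss the closed first and third quadrants and meet both of the others. This is impossible for a connected set, so the claim holds. Every segment makes an angle of $\pi/4$ with both axes of one of these frames. Hence $4\ell\le\operatorname{diam}S\le2\sqrt2$.

For the last bound we may assume that $\gamma>0$. The vertical section of the rhombus containing $S$ at distance $r$ from its center has length at most $\big(\frac12(1+\sec\gamma)-r\tan\gamma\big)_+$. If $2\ell<0.55+\sin\gamma$, integration gives
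\[
\lambda(S)\le(0.55+\sin\gamma)(1+\cos\gamma-0.55\tan\gamma).
\]
Both factors are positive and concave in our range, so they lie below their tangent lines at $\gamma=\pi/6$. The product of these tangent lines is a quadratic with maximum $1.626\ldots$, a contradiction.
\end{proof}

Let $\ytop(x)$ and $\ybot(x)$ be the largest and smallest ordinates of a point of $S$ with abscissa $x$, and put
\[
E(S)=\int_{\ell<|x|<2\ell}\ytop(x)\,dx-\int_{|x|<\ell}\ybot(x)\,dx .
\]
The two domains of integration have the same length. So $E$ is invariant under vertical translation, and if $\bar S$ is the reflection of $S$ in the line $y=1/2$, then
\begin{equation}\label{eq:split}
\lambda(S)\le\int_{-2\ell}^{2\ell}(\ytop-\ybot)\,dx=E(S)+E(\bar S).
\end{equation}
Given Lemma~\ref{lem:apriori}, each term on the right can be bounded by using one motion only.

\begin{prop}\label{prop:half}
$E(S)\le\muR/2$.
\end{prop}

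We prepare the proof by rounding off the two ends of the sofa. Let $S_R=S\cap\{x\ge\ell\}$ and $S_L=S\cap\{x\le-\ell\}$. Translate $S$ upwards until the top of $S_R\cup S_L$ is at height $1$. Then $S$ still lies in $y\ge0$. Define
\[
p(t)=\max_{z\in S_R}z\cdot u_t,\qquad q(t)=\max_{z\in S_L}z\cdot v_t,
\]
and let $P,Q,\bx,a,b,U$ refer to this pair. Consider the convex sets
\[
W_R=\{z:\ x\le\ell,\ P_z\le0\text{ on }[0,\pi/2]\},\qquad W_L=\{z:\ x\ge-\ell,\ Q_z\le0\text{ on }[0,\pi/2]\},
\]
and put
\[
\hat p(t)=1+\min_{z\in W_R}z\cdot u_t,\qquad \hat q(t)=1+\min_{z\in W_L}z\cdot v_t,\qquad s_R=\hat p-p,\qquad s_L=\hat q-q .
\]
This replaces the flatter parts of the two ends by arcs of unit radius, as in the classical completion of a set to a body of constant width. Objects attached to $(\hat p,\hat q)$ carry a hat.

Clearly $s_R\ge0$. The set $W_R$ is closed under moving up, and under moving right as far as $x=\ell$. So it contains $o_R=(\ell,\hat Y(\pi/2))$, which is a lowest point. Since $p(t)\le2\ell\cos t+p(\pi/2)\sin t$, it also contains $(2\ell-1,p(\pi/2))$. This shows that $s_R(0)=0$ and that
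\begin{equation}\label{eq:wedge}
W_R\text{ contains the triangle with vertices }o_R,\ \ o_R+(0,1),\ \ o_R+(\ell-1,1).
\end{equation}
For every $z$ the set $\{t:\hat P_z(t)>0\}$ is an interval, because $\hat P_z(t)$ is a minimum of linear functions of $u_t$. All of this, and the next lemma, has a mirror image on the left, with $o_L=(-\ell,\hat Y(0))$.

\begin{lem}\label{lem:round}
(i) The function $\hat p$ is $C^{1,1}$ and $0\le\hat p+\hat p''\le1$. Where $s_R>0$ we have $\hat p+\hat p''=1$.

\noindent(ii) The point $\bA(t)=\hat pu_t+\hat p'v_t$ moves weakly up and to the left, from the line $x=2\ell$ to $o_R+(0,1)$. For each $t$, either $\bA(t)$ has ordinate at most $1$, or $\bA(t)=o_R+u_t$.

\noindent(iii) With $I_R=\int s_R'^2$, we have $\int s_R^2\le I_R/4$, $\ s_R(\pi/2)^2\le\pi I_R/4$, and $s_R\le0.3$.
\end{lem}

\begin{proof}
(i) Let $0<t_0<\pi/2$, and let $z$ minimize $z\cdot u_{t_0}$ on $W_R$. Since $W_R$ has interior points, $u_{t_0}$ lies in the cone generated by the inner normals of the constraints that are tight at $z$. Such a normal is either $-u_0$ or some $u_t$ with $s_R(t)=0$. If $s_R(t_0)>0$, then $u_{t_0}$ lies strictly between two of them. So $\hat p(t)=1+z\cdot u_t$ on the whole component of $\{s_R>0\}$ containing $t_0$. If that component contains $\pi/2$, then one of the two normals is $-u_0$, and $z=o_R$.

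In all cases $1+z\cdot u_t$ touches $\hat p$ from above at $t_0$. Also a function $z'\cdot u_t$ touches $\hat p$ locally from below there: take a support point $z'\in S_R$ if $s_R(t_0)=0$, and $z'=z+u_{t_0}$ otherwise. This proves (i), and shows that $\bA(t_0)=z'=z+u_{t_0}$.

(ii) We have $\bA'=(\hat p+\hat p'')v_t$ and $\hat p(0)=2\ell$. If $s_R(\pi/2)>0$, then $\bA(t)=o_R+u_t$ on the last component of $\{s_R>0\}$. There $\ell+\cos t\le2\ell$, so this component lies in $[\pi/4,\pi/2]$. At its left end $\bA$ belongs to $S_R$, so until then its ordinate is at most $1$. If $s_R(\pi/2)=0$, the ordinate is at most $1$ throughout. The abscissa of $\bA(\pi/2)$ is then $-\hat p'(\pi/2)\ge-p'(\pi/2-)\ge\ell$, and it is at most $\ell$ because $\bA(\pi/2)-(0,1)\in W_R$.

(iii) Each component of $\{s_R>0\}$ either has length at most $\pi/2$ with $s_R$ vanishing at both ends, or has length at most $\pi/4$ with $s_R$ vanishing at one end. The first two bounds follow from the Wirtinger and Cauchy--Schwarz inequalities.

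If $s_R(t_0)=0$ and $t_0>0$, then $\bA(t_0)\cdot u_t\le p(t)\le\hat p(t)\le1+(\bA(t_0)-u_{t_0})\cdot u_t$ for all $t$. So $s_R(t)\le1-\cos(t-t_0)<0.3$ whenever $|t-t_0|\le\pi/4$. This leaves only the points $t<t_0-\pi/4$ of a component $(0,t_0)$. On such a component $\hat p(t)=1+z\cdot u_t$, where $x=2\ell-1$ and $y\le1-\sin t_0<0.3$. The abscissa of $\bA(t_0)$ is at least $\ell$, so $\cos t_0\ge1-\ell$. This gives $t_0<1.28$ and $t<0.5$. Since $p(t)\ge2\ell\cos t$, we get $s_R(t)\le1-\cos t+0.3\sin t<0.27$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:half}]
Let $V$ be the strip $|x|<\ell$, let $\lambda_V$ be area restricted to $V$, and put $Z=\{z\in V:y<\ybot(x)\}$. By Lemma~\ref{lem:motion}, $S$ misses each of the sets
\begin{equation}\label{eq:forbidden}
\{y<0\},\qquad\{z:P_z(\pi/2-\gamma)>0\},\qquad U_t\quad(0\le t\le\pi/2-\gamma).
\end{equation}
They are closed under moving down, so $Z$ contains their intersections with $V$.

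The convex set $\{x\ge0,\ y\ge0,\ z\cdot u_t\le p(t)\text{ for all }t\}$ has area $\frac12\int(p^2-p'^2)$. It contains $S_R$ and the rectangle $[0,\ell]\times[0,p(\pi/2)]$. Together with the same remark on the left, this bounds the first integral in $E(S)$ by
\[
\Lambda(p,q)=\frac12\int(p^2-p'^2+q^2-q'^2)-\ell\,p(\pi/2)-\ell\,q(0).
\]
Write $\hat U\cap V=\{z\in V:y<\hat y(x)\}$. Then
\begin{equation}\label{eq:start}
E(S)\le\Lambda(p,q)-\int_{-\ell}^\ell\hat y\,dx+\lambda_V(\hat U\setminus Z)-\lambda_V(Z\setminus\hat U).
\end{equation}
We estimate the right side in five steps. We use the abbreviations
\[
\Psi(r)=\frac{(r-0.76)_+^2}{5.04},\qquad \sigma=\hat Y(0)_-+\hat Y(\pi/2)_- .
\]
By our normalization one of the two terms in $\sigma$ is zero, and $\sigma\le1$.

\smallskip
\emph{Step 1: the area gained by rounding.} Expand $\Lambda$ around $(\hat p,\hat q)$ and integrate by parts. The boundary terms cancel, because $s_R(0)=0$ and $\hat p'(\pi/2)=-\ell$, and likewise on the left. By Lemma~\ref{lem:round},
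\begin{equation}\label{eq:step1}
\Lambda(\hat p,\hat q)-\Lambda(p,q)=\sum_{i=R,L}\int\Big(s_i+\frac{s_i'^2-s_i^2}2\Big)\ge\int(s_R+s_L)+\frac38(I_R+I_L).
\end{equation}

\emph{Step 2: the rounded configuration.} We show that there is a path $\bc$ as in Section~\ref{sec:variational} with
\begin{equation}\label{eq:step2}
\Lambda(\hat p,\hat q)-\int_{-\ell}^\ell\hat y\,dx\le F(\bc)-\int\big(\Psi(\hat a)+\Psi(\hat b)\big)+\frac{\sigma^3}{12\ell}.
\end{equation}
Apply Lemma~\ref{lem:wind} to $\hat\bx$, with $t_1=0$, $t_2=\pi/2$ and a horizontal line far below. Let $z$ be above that line, and let $n_0^*$ count the clockwise crossings of the half-axis of argument $0$. The lemma gives $n_0-n_0^*=k-\one_{\hat U_0}$. The set of times at which $z\in\hat U_t$ is an intersection of two intervals, hence an interval. If it is not empty, it ends either at $\pi/2$ or with an exit from the first quadrant. So $\one_{\hat U}=\one_{\hat U_{\pi/2}}+n_1+n_0^*$, and therefore
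\[
\one_{\hat U}-\one_{\hat U_0}-\one_{\hat U_{\pi/2}}=n_0+n_1-k .
\]
Here $\hat U_0=\{x<2\ell-1,\ y<\hat Y(0)\}$ and $\hat U_{\pi/2}=\{x>1-2\ell,\ y<\hat Y(\pi/2)\}$, with $|2\ell-1|<\ell$. The left side vanishes outside $V$. Indeed, a point with $x>\ell$ is in $\hat U_{\pi/2}$ if it is lower than $o_R$, and has $\hat P_z\le0$ for all $t$ otherwise. Integrating with Lemma~\ref{lem:cross} and Green's formula, we find
\[
\int_{-\ell}^\ell\hat y\,dx=(3\ell-1)\big(\hat Y(0)+\hat Y(\pi/2)\big)+\int\hat Y\hat X'+\frac12\int(\hat a_+^2+\hat b_+^2).
\]

Raising $\hat\bx$ by $r$ increases both terms on the left of \eqref{eq:step2} by $2\ell r$ and does not change $\hat a,\hat b$. So for the next computation we may assume that $\hat\bx(\pi/2)=-\hat\bx(0)$. Put $\bc=\hat\bx+\frac12(u_t+v_t)-(0,\frac12)$. Then $\bc(\pi/2)=-\bc(0)$, $f_1=\hat a+\frac12$, $f_2=\hat b+\frac12$, and
\begin{gather*}
\int\hat Y\hat X'=-\frac12\int\hat\bx\times\hat\bx',\qquad \int(\hat P+\hat Q)=\int(\hat a+\hat b)-(4\ell-2),\\
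\int\bc\times\bc'=\int\hat\bx\times\hat\bx'+\int(\hat a+\hat b)-(4\ell-2)+\frac\pi4-\frac12 .
\end{gather*}
Substituting these into \eqref{eq:outer}, we see that the left side of \eqref{eq:step2} equals
\[
\frac{\pi-1}4+\int\Big(\frac32\,\bc\times\bc'-\frac12\big(f_1^2+f_2^2+\hat a_+^2+\hat b_+^2\big)\Big).
\]
By the definition of $\Phi$ we have $\frac12(f_1^2+\hat a_+^2)\ge\Phi(f_1)+\Psi(\hat a)-\frac12(1+\hat a)_-^2$, and likewise for $f_2$ and $\hat b$.

To bound the negative parts, return to the original height. By \eqref{eq:contact}, $1+\hat a=\hat q-\bA\cdot v_t$. Both alternatives in Lemma~\ref{lem:round}(ii) give $\bA\cdot v_t\le(\ell,1)\cdot v_t$. The mirror image of that lemma gives $\hat q\ge(o_L+(0,1))\cdot v_t$. So $1+\hat a\ge2\ell\sin t+\hat Y(0)\cos t$, and the substitution $r=\tan t$ yields
\[
\frac12\int(1+\hat a)_-^2\le\frac12\int_0^\infty\big(\hat Y(0)_--2\ell r\big)_+^2\,dr=\frac{\hat Y(0)_-^3}{12\ell}.
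\]
With the mirror estimate for $\hat b$, this proves \eqref{eq:step2}.

\smallskip
\emph{Step 3: the area lost by rounding.} We show that
\begin{equation}\label{eq:step3}
\lambda_V\big(\hat U\setminus(U\cup Z)\big)\le\int(s_R+s_L)+\int\big(\Psi(\hat a)+\Psi(\hat b)\big)+\frac12\sqrt{I_RI_L}.
\end{equation}
We need the elementary inequality
\begin{equation}\label{eq:Psi}
\int_0^{0.3}(e-r)_+\,dr\le\Psi(1+e)=\frac{(e+0.24)_+^2}{5.04}\qquad(e\in\R).
\end{equation}
For $0\le e\le0.3$ it says that $\sqrt{2.52}\,e\le e+0.24$. For $e\ge0.3$ it says that $e^2-1.032e+0.2844\ge0$, and this quadratic has negative discriminant.

Let $z\in V$ with $y\ge0$. First suppose that $z\in U(\hat p,q)\setminus U(p,q)$. Then $z\notin W_R$, so the interval $\{\hat P_z>0\}$ contains a time at which $P_z>0$, and hence $Q_z\le0$. It also contains a time at which $Q_z>0$. Between them is a boundary point $t$ of $\{Q_z>0\}$, and there $P_z(t)\le0<\hat P_z(t)$. So
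\[
z=\bx(t)+ru_t,\qquad 0\le r\le s_R(t).
\]
The Jacobian of this map is $|b+r|$. By \eqref{eq:contact}, for almost every $t$ the point $z+v_t-(b+r)u_t$ belongs to $S_L$. Its ordinate is at most $1$, which forces $b+r\ge-1$. Since $b+r=\hat b-s_L'-(s_R-r)$, we get
\[
|b+r|\le1+|s_L'|+\big(\hat b-1-(s_R-r)\big)_+ .
\]
By \eqref{eq:Psi} and Lemma~\ref{lem:round}(iii), these points cover an area of at most
\[
\int\big(s_R+s_R|s_L'|+\Psi(\hat b)\big)\le\int\big(s_R+\Psi(\hat b)\big)+\frac12\sqrt{I_RI_L}.
\]

Next suppose that $z\in U(\hat p,\hat q)\setminus U(\hat p,q)$. In the same way, $z=\hat\bx(t)-rv_t$ with $0\le r\le s_L(t)$, and the Jacobian is $|\hat a-r|$. Now $\bA(t)=z+u_t-(\hat a-r)v_t$. If $\bA(t)$ has ordinate at most $1$, then $\hat a-r\ge-1$ as before. Otherwise $z=o_R+(\hat a-r)v_t$, and $\hat a-r>0$ because $x<\ell$. So $|\hat a-r|\le1+(\hat a-1-r)_+$, and these points cover an area of at most $\int(s_L+\Psi(\hat a))$. This proves \eqref{eq:step3}.

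\smallskip
\emph{Step 4: a low end.} If $\sigma>0$, then $o_R$ or $o_L$ is at distance $\sigma$ below the $x$-axis. The triangle \eqref{eq:wedge} and its mirror image are disjoint from $\hat U$, and their parts below the axis lie in $Z$ up to a null set. Hence
\begin{equation}\label{eq:step4}
\lambda_V\big((Z\setminus\hat U)\cap\{y<0\}\big)\ge\frac{(1-\ell)\sigma^2}2\ge\frac{\sigma^3}{12\ell}+0.02\,\sigma^2,
\end{equation}
where we used $\sigma\le1$ and $0.41\le\ell\le1/\sqrt2$.

\smallskip
\emph{Step 5: the missing angles.} We show that
\begin{equation}\label{eq:step5}
\lambda_V(U\setminus Z)\le\lambda_V\big((Z\setminus\hat U)\cap\{y\ge0\}\big)+\frac{s_L(0)^2}4,
\end{equation}
with strict inequality unless $U\cap V\subset Z$. If this inclusion holds there is nothing to prove, so let $z\in(U\cap V)\setminus Z$. Put $\beta=\pi/2-\gamma$. By \eqref{eq:forbidden} we have $y\ge0$, $P_z(\beta)\le0$, and $P_z(t)>0$ for some $t>\beta$. In particular $\gamma>0$.

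Let $o$ be the point with ordinate $1$ and $o\cdot u_\beta=p(\beta)$. Then $p(t)\le o\cdot u_t$ on $[\beta,\pi/2]$, so $o-z\in\Delta_\gamma$. With $\tau=\tan(\gamma/2)$ it follows that
\[
\lambda_V(U\setminus Z)\le\lambda(\Delta_\gamma)=\tau-\arctan\tau\le\tau^3/3 .
\]
There is also a point $z'\in S_R$ with $z'-z\in\Delta_\gamma$. Its ordinate is at least $\cos\gamma$, so $p(\beta)\ge\ell\sin\gamma+\cos^2\gamma$. The line bounding the half-plane $\{P_z(\beta)>0\}$ in \eqref{eq:forbidden} has slope $-\tan\gamma$, and at $x=-\ell$ its height is therefore at least $(2\ell-\sin\gamma)\tan\gamma\ge0.55\tan\gamma$.

Since $s_L(0)\ge\hat Y(0)_+$, we can raise the mirror image of the triangle \eqref{eq:wedge} until its lowest vertex is $(-\ell,s_L(0))$. It stays in $W_L$, and it lies in $y\ge0$. Its part below the line has area at least
\[
\frac{(0.55\tan\gamma-s_L(0))_+^2}{2\big((1-\ell)^{-1}+\tan\gamma\big)}\ge\frac{(0.55\tan\gamma-s_L(0))_+^2}{8.4}.
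\]
By the Cauchy--Schwarz inequality, the right side of \eqref{eq:step5} is thus at least
\[
\frac{(0.55\tan\gamma)^2}{12.4}=\frac{1.21\,\tau^2}{12.4\,(1-\tau^2)^2}>\frac{\tau^3}3 .
\]
The last inequality holds because $\tau(1-\tau^2)^2\le16/(25\sqrt5)<0.29$. This proves \eqref{eq:step5}.

\smallskip
To finish, note that $\frac12\sqrt{I_RI_L}\le0.36I_R+0.175I_L$ and $s_L(0)^2/4\le\pi I_L/16\le0.197I_L$. Inserting \eqref{eq:step1}, \eqref{eq:step2}, \eqref{eq:step3}, \eqref{eq:step4} and \eqref{eq:step5} into \eqref{eq:start}, we obtain
\begin{equation}\label{eq:final}
E(S)\le F(\bc)-0.003\,(I_R+I_L)-0.02\,\sigma^2 .
\end{equation}
By Proposition~\ref{prop:F}, this is at most $\muR/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ambi}]
The reflection $\bar S$ is also an ambidextrous moving sofa, so \eqref{eq:split} and Proposition~\ref{prop:half} give $\lambda(S)\le\muR$.

Suppose that $\lambda(S)=\muR$. Then equality holds throughout the previous proof. By \eqref{eq:final}, $s_R=s_L=0$ and $\sigma=0$. Hence $Y(0)=Y(\pi/2)=0$, and $\bc(0)=(2\ell-\frac12,0)$ is on the positive $x$-axis. Proposition~\ref{prop:F} now determines $\bc$, and with it $\ell$, $p$, $q$ and $\hat y$.

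Equality in Steps 4 and 5 shows that $\ybot\ge\hat y$ on $(-\ell,\ell)$, with equality almost everywhere. The same is then true with $\hat y_+$ in place of $\hat y$. The function $\hat y_+$ is continuous, since the quadrants $U_t$ have uniformly bounded slopes except for $t$ near $0$ and $\pi/2$, where their heights tend to $0$. By \eqref{eq:wedge} it tends to $0$ at $\pm\ell$. In particular $S$ touches the $x$-axis, so our upward translation was trivial. On $\ell\le|x|\le2\ell$, the function $\ytop$ is at most the continuous upper boundary determined by $p$ and $q$. That boundary has height $1$ at $\pm\ell$, and equality in \eqref{eq:start} shows that it agrees with $\ytop$ almost everywhere.

The same statements hold for $\bar S$. So $S$ lies between the graphs of two continuous functions on $[-2\ell,2\ell]$ that do not depend on $S$. By equality in \eqref{eq:split}, it fills the region between them up to a null set. As $S$ is closed and meets every vertical section, it is the whole region. Thus there is at most one maximizer up to translation, and $\Sigma$ is one.
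\end{proof}

\section{Concluding remarks}

The ambidextrous problem is sometimes posed for a Z-shaped hallway whose two corners are far apart. Seen from the middle section, the two turns are then related by a half-turn of the plane instead of a reflection. The proof of Theorem~\ref{thm:ambi} covers this version too. The functional $E$ is invariant under $x\mapsto-x$, and in Lemma~\ref{lem:apriori} one only has to replace the condition $t<\gamma_2$ by $t>\pi/2-\gamma_2$.

Several questions remain. We have made no attempt to optimize the constants in Theorems~\ref{thm:main} and~\ref{thm:angle}. The proof of Theorem~\ref{thm:ambi} uses connectedness, and we do not know whether a disconnected shape that turns both ways can have area greater than $\muR$. Nor have we proved an analogue of \eqref{eq:main} for $\Sigma$. Finally, the counting in Section~\ref{sec:paths} depends very little on the corner being a right angle, and it would be interesting to apply it to hallways with other angles.

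\end{document}
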